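\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\OC}{\mathcal O_C}
\newcommand{\Ob}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The cokernel of the integral Hodge--Tate map\\ for $p$-divisible groups}
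\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a $p$-divisible group over $\OC$ of dimension $d$ and codimension $c$. For every prime $p$, we determine which modules occur as the cokernel of the Hodge--Tate map $T_pG\otimes\OC\to\omega_{G^\vee}$. The possible valuations of its elementary divisors are the $c$ smallest eigenvalues of the matrices $\sum_{m\geq0}p^{-m}U^mPU^{-m}$, where $P$ is an orthogonal projector of rank $d$ on $\mathbb C^{c+d}$ and $U$ is unitary. We also find the optimal bound for each partial sum of these valuations, which sharpens the bound $\frac1{p-1}$ of Faltings and Fargues. A group with cokernel of maximal length has minimal special fiber in the sense of Oort. Finally, we express the cokernel through the degrees of the subgroups of $G[p]$.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$ and an algebraically closed field $C\supset\Q_p$, complete for a real valuation $v$ with $v(p)=1$. Let $G$ be a $p$-divisible group over $\OC$. An element of $T_pG$ is a homomorphism $G^\vee\to\mu_{p^\infty}$, and pulling back the standard invariant differential defines the Hodge--Tate map
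\[\alpha_G:T_pG\otimes_{\Z_p}\OC\longrightarrow\omega_{G^\vee}.\]
It becomes surjective after inverting $p$. Its cokernel measures the distance between the \'etale and the coherent integral structures on $\omega_{G^\vee}[\frac1p]$.

The rational statement goes back to Tate \cite{Ta}. Integral versions are due to Fontaine \cite{Fon} and Faltings \cite{Fal}; see also Chambert-Loir \cite{CL}. The standard general estimate is that of Fargues \cite[Th.~II.1.1]{Far08}: at least for odd $p$, the cokernel is killed by $p^{1/(p-1)}$. Exact information is available in special cases. Near the ordinary locus, Fargues \cite{Far11} computed the length of the cokernel from the Hasse invariant, and Hernandez \cite{Her} obtained a similar formula in the presence of endomorphisms. For elliptic curves the answer is governed by the Katz--Lubin theory of the canonical subgroup \cite{Ka}.

By Scholze--Weinstein \cite{SW13}, the lattice $T_pG$ and the rational map $\alpha_G[\frac1p]$ determine $G$, and hence the cokernel. Their theorem does not say what the cokernel can be.

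\begin{ques}\label{Q}
Which $\OC$-modules occur as $\Coker(\alpha_G)$, for $G$ of given dimension and height? In particular, how large can this module be?
\end{ques}

We know of no conjectured answer in the literature. This paper gives a complete answer, with no condition on $p$ or on the Hasse invariant.

\subsection{Main results}

\subsubsection{The classification}

Suppose that $G$ has dimension $d\geq1$, codimension $c\geq1$ and height $h=c+d$. Write
\[\Coker(\alpha_G)\cong\bigoplus_{j=1}^c\OC/x_j\OC,\qquad a_j(G)=v(x_j),\qquad a_1(G)\geq\dots\geq a_c(G)\geq0.\]
The tuple $a(G)$ lies in $\Gamma^c$, where $\Gamma=v(C^\times)\subset\R$.

Fix an orthogonal projector $P$ of rank $d$ on $\mathbb C^h$. For a unitary matrix $U$ of size $h$, consider the Hermitian matrix
\[H_U=\sum_{m\geq0}p^{-m}\,U^mPU^{-m}.\]
List its $c$ smallest eigenvalues in decreasing order, and let $\PP_{d,c}\subset\R^c$ be the set of tuples obtained as $U$ varies.

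\begin{thm}[proved in \S\ref{SSec-Proofs}]\label{Thm-Class}
The set $\PP_{d,c}$ is a convex polytope with rational vertices. The tuples $a(G)$, for $G$ of dimension $d$ and codimension $c$ over $\OC$, are exactly the points of $\PP_{d,c}\cap\Gamma^c$.
\end{thm}

The polytope is a projection of one cut out by Horn's inequalities, so it can be computed for any given $p,c,d$. See Example~\ref{Ex-DimOne} for $d=1$.

\subsubsection{Optimal bounds}

For integers $d\geq0$ and $k\geq1$, put
\[f(d,k)=\sum_{m\geq1}p^{-m}\min\bigl\{d,\ k,\ \dist(mk,(d+k)\Z)\bigr\}.\]

\begin{thm}[proved in \S\ref{SSec-Proofs} and \S\ref{SSec-Extremal}]\label{Thm-Bound}
Let $G$ have dimension $d\geq1$ and codimension $c\geq1$.
\begin{enumerate}
\item[(1)] For $1\leq k\leq c$ we have $a_1(G)+\dots+a_k(G)\leq f(d,k)$.
\item[(2)] For each such $d,c,k$, equality holds for some $G$.
\item[(3)] If equality holds for $k=c$, then the special fiber of $G$ is Oort's minimal isoclinic group of dimension $d$ and codimension $c$.
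\end{enumerate}
\end{thm}

\begin{cor}[proved in \S\ref{SSec-Examples}]\label{Cor-Bound}
\begin{enumerate}
\item[(1)] In dimension $d$ and any codimension $c\geq1$, the maximum of $a_1(G)$ is
\[\frac1{p-1}-\frac1{p^{d+1}-1}.\]
\item[(2)] If $G$ is the $p$-divisible group of an abelian scheme of dimension $g$ over $\OC$, then the cokernel of $\wedge^g\alpha_G$ is killed by $p^{gp/(p^2-1)}$. This exponent is optimal for every $g$ and $p$.
\end{enumerate}
\end{cor}

Thus the constant $\frac1{p-1}$ is never attained, although no smaller constant works in all dimensions. In (2), it would only give the exponent $\frac g{p-1}$.

\subsubsection{Subgroups of small degree}

Following Fargues \cite{Far10}, the degree of a finite flat group scheme $H$ over $\OC$ is the length of $\omega_H$, normalized so that $\deg\mu_p=1$. For $0\leq r\leq h$, let $\delta_r(G)$ be the least degree of a closed flat subgroup of $G[p]$ of order $p^r$.

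\begin{thm}[proved in \S\ref{SSec-Subgroups}]\label{Thm-Subgroups}
For $1\leq r\leq c$ we have
\[a_{c+1-r}(G)=\frac p{p-1}\bigl(\delta_r(G)-\delta_{r-1}(G)\bigr).\]
In particular, $G[p]$ has a closed flat subgroup of order $p^c$ and degree at most $\frac{p-1}pf(d,c)$, and this bound is optimal.
\end{thm}

For $c=d=g$ the bound is $\frac g{p+1}$. When $g=1$, this is the degree of the subgroups of order $p$ of an elliptic curve without canonical subgroup.

\begin{rmk}
The proofs reduce the Breuil--Kisin--Fargues module of $G$ modulo $p$. This gives three lattices $\Lambda\subset L\subset\varphi L$ over $\mathcal O_{C^\flat}$, with relative positions $\lambda$, $(1^d,0^c)$ and $p\lambda$. The cokernel can be read off from $\lambda$, and the existence of such a triangle is the only constraint on $\lambda$.

Over discretely valued fields, lattices in a prescribed position relative to their Frobenius image form the Kisin varieties, studied for the trivial $\varphi$-module by Caruso \cite{Car}. The passage from triangles of lattices to Hermitian matrices is the solution of Horn's problem by Klyachko \cite{Kl} and Knutson--Tao \cite{KT}, combined with the theorem of Green and Klein.
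\end{rmk}

\subsection{Organization}

In \S\ref{Sec-Lattice} we attach a lattice to $G$ and show that every lattice of this kind occurs. The computations are made in \S\ref{Sec-Types}, for an arbitrary such lattice. We apply them to the Hodge--Tate map in \S\ref{Sec-Main}. Subgroups and examples are treated in \S\ref{Sec-Subgroups}.

\subsection{Notation}

Let $\Ob=\mathcal O_{C^\flat}$, with maximal ideal $\mathfrak m$, residue field $\kappa$ and valuation $v(x)=v(x^\sharp)$. The value group of $C^\flat$ is $\Gamma$, which is a $\Q$-vector space containing $\Q$. Let $A=W(\Ob)$, with Frobenius $\varphi$. Put $\xi=p-[p^\flat]$, so that $A/\xi=\OC$, and let $\varpi$ be the image of $\xi$ in $\Ob$. Then $v(\varpi)=1$ and $\Ob/\varpi=\OC/p$.

A finitely presented torsion module $Y$ over $\Ob$ or $\OC$ is a finite sum of cyclic modules with annihilators $(x_i)$. Its \emph{type} $t_1(Y)\geq t_2(Y)\geq\cdots$ is the list of the $v(x_i)$, padded with zeros when convenient. Its \emph{length} is $\ell(Y)=\sum_it_i(Y)$. Length is additive in short exact sequences, as one sees by taking determinants. The type of a square matrix with nonzero determinant is the type of its cokernel. Spectra of Hermitian matrices are listed in decreasing order.

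\section{The Frobenius lattice of a $p$-divisible group}\label{Sec-Lattice}

\subsection{Frobenius lattices}

Let $\VV$ be a $C^\flat$-vector space of dimension $h$, and let $\varphi:\VV\to\VV$ be a bijection which is semilinear for $x\mapsto x^p$. By Lang's theorem, $\VV=\VV^{\varphi=1}\otimes_{\F_p}C^\flat$. We put
\[\Lambda=\VV^{\varphi=1}\otimes_{\F_p}\Ob,\]
so that $\varphi\Lambda=\Lambda$. A lattice in $\VV$ is a free $\Ob$-submodule of rank $h$.

\begin{dfn}
Let $h=c+d$ with $c,d\geq0$. A \textbf{Frobenius lattice of signature $(d,c)$} is a lattice $L$ in such a pair $(\VV,\varphi)$ with $L\subset\varphi L$ and $\varphi L/L\cong(\Ob/\varpi)^d$.
\end{dfn}

\begin{lem}\label{Lem-Triangle}
Let $L\subset\VV$ be a lattice with $L\subset\varphi L$. Then $\Lambda\subset L$. If $L/\Lambda$ has type $\lambda$, then $\varphi L/\Lambda$ has type $p\lambda$. In particular, $\Lambda$ is the only lattice which equals its image under $\varphi$.
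\end{lem}

\begin{proof}
Let $|\cdot|_L$ be the norm with unit ball $L$. If $\varphi x=x$, then
\[|x|_L^p=|\varphi x|_{\varphi L}=|x|_{\varphi L}\leq|x|_L,\]
so $x\in L$. Now choose a basis $e_i$ of $\Lambda$ and elements $x_i\in\Ob$ such that the $x_i^{-1}e_i$ form a basis of $L$. Then the $\varphi e_i$ form a basis of $\Lambda$, and the $x_i^{-p}\varphi e_i$ form a basis of $\varphi L$. This gives the second assertion. If $\varphi L=L$, then $p\lambda=\lambda$, so $L=\Lambda$.
\end{proof}

\begin{dfn}
The \textbf{type} of a Frobenius lattice $L$ is the type $\lambda=(\lambda_1,\dots,\lambda_h)$ of $L/\Lambda$. We put
\[Q(L)=L/(\Lambda+\varpi\varphi L).\]
\end{dfn}

\subsection{The lattice $L(G)$}

Consider triples $(M,N,\varphi_M)$, where $M$ is a finite free $A$-module, $N$ is a submodule with $\xi M\subset N\subset M$, and $\varphi_M:N\to M$ is a $\varphi$-linear bijection. These are the Breuil--Kisin--Fargues modules with $M\subset\varphi_M(M)\subset\varphi(\xi)^{-1}M$, written with $N=\varphi_M^{-1}(M)$. We use the following classification, together with its compatibility with crystalline Dieudonn\'e theory.

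\begin{thm}[{Scholze--Weinstein \cite[\S14.4, Thm.~17.5.2]{SW20}}]\label{Thm-SW}
There is a covariant equivalence $G\mapsto(M,N,\varphi_M)$ from $p$-divisible groups over $\OC$ to such triples, with the following properties.
\begin{enumerate}
\item[(1)] The rank of $M$ is the height of $G$, and $\Q_p/\Z_p$ corresponds to $(A,A,\varphi)$.
\item[(2)] The module $M/\xi M$ is naturally the Lie algebra of the universal vector extension of $G$. In particular, there is a functorial exact sequence
\[0\to\omega_{G^\vee}\to M/\xi M\to\Lie G\to0.\]
\item[(3)] The module $M\otimes_AW(\kappa)$ is the covariant Dieudonn\'e module of $G_\kappa$, with $F$ induced by $x\mapsto\varphi_M(\xi x)$ and $V$ induced by $\varphi_M^{-1}$.
\end{enumerate}
\end{thm}

\begin{construction}\label{Constr}
Let $G$ have height $h$ and triple $(M,N,\varphi_M)$. As $\varphi$ is an automorphism of $A$, the module $N$ is free of rank $h$.

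The quotient $M/N$ is $p$-torsion free. Indeed, if $x\in M$ and $px\in N$, then $p(\xi x)\in\xi N$. Since $N/\xi N$ is $p$-torsion free, we get $\xi x\in\xi N$, so $x\in N$. Hence $M/N$ is a finite free $\OC$-module, and $N/pN\to M/pM$ is injective. Put
\[L(G)=N/pN\ \subset\ \VV=(M/pM)\otimes_\Ob C^\flat,\]
and let $\varphi$ be induced by $\varphi_M$. Then $\varphi L(G)=M/pM$. So $L(G)$ is a Frobenius lattice, and the first entry of its signature is the rank of $M/N$.

By full faithfulness,
\[T:=T_pG=\mathrm{Hom}(\Q_p/\Z_p,G)=\{x\in N\mid\varphi_Mx=x\}.\]
This description shows that $T\cap pN=pT$. Thus $T/pT$ injects into $\VV^{\varphi=1}$. Both have $p^h$ elements, so
\begin{equation}\label{Eq-Tate}
\VV^{\varphi=1}=T/pT,\qquad\Lambda=(T/pT)\otimes_{\F_p}\Ob.
\end{equation}
\end{construction}

\begin{lem}\label{Lem-Realize}
Every Frobenius lattice is isomorphic to $L(G)$ for some $G$.
\end{lem}

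\begin{proof}
Let $L$ have signature $(d,c)$. Choose an identification $\varphi L=\Ob^h$ such that $L$ is spanned by the columns of $\mathrm{diag}(\varpi I_d,I_c)$. The images of these columns under $\varphi$ form a matrix in $\mathrm{GL}_h(\Ob)$. Lift it to $g\in\mathrm{GL}_h(A)$. Let $M=A^h$, let $N$ be spanned by the columns of $\mathrm{diag}(\xi I_d,I_c)$, and let $\varphi_M$ send these to the columns of $g$. Now apply Theorem~\ref{Thm-SW}.
\end{proof}

\section{Types of Frobenius lattices}\label{Sec-Types}

In this section $c,d\geq0$ and $h=c+d$. Inequalities involving an index outside $\{1,\dots,h\}$ are to be omitted.

\subsection{The module $Q(L)$}

\begin{lem}\label{Lem-Interlace}
Let $0\to Y'\to Y\to Y''\to0$ be an exact sequence of finitely presented torsion $\Ob$-modules.
\begin{enumerate}
\item[(1)] For all $i$, we have $t_i(Y')\leq t_i(Y)$ and $t_i(Y'')\leq t_i(Y)$.
\item[(2)] If $Y''$ is generated by $k$ elements, then $t_{i+k}(Y)\leq t_i(Y')$ for all $i$.
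\end{enumerate}
\end{lem}

\begin{proof}
For nonzero $x\in\Ob$, we have $t_i(Y)\leq v(x)$ if and only if $xY$ is generated by fewer than $i$ elements. The number of generators does not increase on passing to a quotient. It does not increase on passing to a finitely generated submodule either, because finitely generated submodules of $\Ob^n$ are free of rank at most $n$. This gives (1). For (2), note that $xY/xY'$ is a quotient of $Y''$.
\end{proof}

\begin{prop}\label{Prop-Q}
Let $L$ be a Frobenius lattice of signature $(d,c)$ and type $\lambda$. Then $p\lambda_d\geq1\geq p\lambda_{d+1}$. In the exact sequence
\[0\to B\to L/\Lambda\to Q(L)\to0,\]
the kernel $B$ has type $(p\lambda_1-1,\dots,p\lambda_d-1)$, and $Q(L)$ has type $(p\lambda_{d+1},\dots,p\lambda_h)$.
\end{prop}

\begin{proof}
Let $E=\varphi L/\Lambda$, which has type $p\lambda$. Then $B=\varpi E$. Since $B\subset L/\Lambda$, we have $p\lambda_1-1\leq\lambda_1$, so $\lambda_1\leq\frac1{p-1}\leq1$. The quotient of $E$ by $L/\Lambda$ is generated by $d$ elements. Lemma~\ref{Lem-Interlace}(2) therefore gives $p\lambda_{d+1}\leq\lambda_1\leq1$.

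The exact sequence of $\Ob/\varpi$-modules
\[0\to Q(L)\to E/\varpi E\to\varphi L/L\to0\]
splits, because its last term is free. Its middle term has type $(\min\{p\lambda_i,1\})_i$. Hence $p\lambda_d\geq1$, and $Q(L)$ has the stated type. Finally, $\varpi E$ has type $(\max\{p\lambda_i-1,0\})_i$.
\end{proof}

\subsection{The possible types}

We recall the solution of Horn's problem, in the form given in \cite{Ful}. The triples $(\beta,\beta',\beta'')$ of spectra of Hermitian matrices $X$, $X'$ and $X+X'$ of size $h$ form a cone $\mathrm{Horn}_h\subset\R^{3h}$. It is defined by finitely many linear inequalities with integer coefficients. A triple of partitions lies in $\mathrm{Horn}_h$ if and only if, over a given discrete valuation ring, there are $h\times h$ matrices $g,g'$ such that $g$, $g'$ and $gg'$ have these types.

\begin{lem}\label{Lem-Horn}
Let $\beta,\beta',\beta''\in\Gamma^h$ be decreasing and nonnegative. There are matrices $g,g'$ over $\Ob$ such that $g,g',gg'$ have types $\beta,\beta',\beta''$ if and only if $(\beta,\beta',\beta'')\in\mathrm{Horn}_h$.
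\end{lem}

\begin{proof}
First replace $C^\flat$ by an algebraic closure of $\overline\F_p((t))$. Finitely many elements of this field lie in a discretely valued subfield, and $\mathrm{Horn}_h$ is a cone. So the statement for this field follows from the recalled theorem.

The type of a matrix is determined by the least valuations of its minors of each size. For fixed $h$, the lemma is therefore a first-order sentence about valued fields. By Robinson's theorem \cite{Rob}, all nontrivially valued algebraically closed fields of characteristic $p$ satisfy the same sentences.
\end{proof}

Put $\mu=(1^d,0^c)$ and
\[\Sp_{d,c}=\{\lambda\in\R^h\mid(\mu,\lambda,p\lambda)\in\mathrm{Horn}_h\}.\]

\begin{lem}\label{Lem-Unitary}
We have $\lambda\in\Sp_{d,c}$ if and only if $p\lambda$ is the spectrum of $H_U$ for some unitary $U$. In particular, $\Sp_{d,c}$ is a rational convex polytope contained in $[0,\frac1{p-1}]^h$.
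\end{lem}

\begin{proof}
The matrix $H_U$ is the unique solution of $H=P+p^{-1}UHU^{-1}$. If its spectrum is $p\lambda$, this equation shows that $\lambda\in\Sp_{d,c}$.

Conversely, let $\lambda\in\Sp_{d,c}$. After a unitary conjugation, there is a Hermitian $X$ of spectrum $\lambda$ such that $H=P+X$ has spectrum $p\lambda$. Then $pX=UHU^{-1}$ for some unitary $U$, and so $H=H_U$. The last assertion follows from $0\leq H_U\leq\frac p{p-1}$.
\end{proof}

\begin{prop}\label{Prop-Types}
The types of the Frobenius lattices of signature $(d,c)$ are exactly the points of $\Sp_{d,c}\cap\Gamma^h$.
\end{prop}

\begin{proof}
Let $L$ have type $\lambda$. The inclusions $L\subset\varphi L$, $\Lambda\subset L$ and $\Lambda\subset\varphi L$ have types $\mu$, $\lambda$ and $p\lambda$. So $\lambda\in\Sp_{d,c}$ by Lemma~\ref{Lem-Horn}.

Conversely, let $\lambda\in\Sp_{d,c}\cap\Gamma^h$. By the same lemma, there are lattices $L_0\subset L\subset L_1$ in $\VV=(C^\flat)^h$ such that $L_1/L$, $L/L_0$ and $L_1/L_0$ have types $\mu$, $\lambda$ and $p\lambda$. Choose $x_i\in\Ob$ with $v(x_i)=\lambda_i$. There are two bases $e_i$ and $e_i'$ of $L_0$ with
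\[L=\bigoplus_i\Ob\,x_i^{-1}e_i,\qquad L_1=\bigoplus_i\Ob\,x_i^{-p}e_i'.\]
Define $\varphi$ by $\varphi e_i=e_i'$ and semilinearity. Then $\varphi L=L_1$, so $L$ is a Frobenius lattice of signature $(d,c)$. Also $\varphi L_0=L_0$, so $L_0=\Lambda$ by Lemma~\ref{Lem-Triangle}. Thus $L$ has type $\lambda$.
\end{proof}

\subsection{The main inequality}

\begin{prop}\label{Prop-Inequality}
Let $L$ have signature $(d,c)$ and type $\lambda$. Put $a_j=p\lambda_{d+j}$, and let $1\leq k\leq c$.
\begin{enumerate}
\item[(1)] We have $a_1+\dots+a_k\leq f(d,k)$. In particular, $a_1<1$.
\item[(2)] Equality holds for some $L$ of signature $(d,c)$.
\item[(3)] If equality holds for $k=c$, then
\begin{equation}\label{Eq-Extremal}
p\lambda_i=1+\lambda_{i+c}\quad(1\leq i\leq d),\qquad p\lambda_{d+j}=\lambda_j\quad(1\leq j\leq c).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Put $n=d+k$. In this proof, indices are read modulo $n$, with representatives $1,\dots,n$. Let $Z=\{d+1,\dots,n\}$. Put $\varepsilon_i=0$ for $i\in Z$ and $\varepsilon_i=1$ otherwise.

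A rotation of the arc $Z\subset\Z/n$ through a distance $s\leq n/2$ moves exactly $\min\{d,k,s\}$ of its elements out of $Z$. Hence
\begin{equation}\label{Eq-f}
f(d,k)=\sum_{m\geq0}p^{-m}\sum_{i\in Z}\varepsilon_{i+mk}.
\end{equation}

(1) By Proposition~\ref{Prop-Q}, $Q(L)$ has a direct summand $Q_k$ of type $(a_1,\dots,a_k)$. Let $Y\subset L/\Lambda$ be its preimage, so that
\[0\to B\to Y\to Q_k\to0\]
is exact. The module $Y$ is generated by $n$ elements. Let $(y_1,\dots,y_n)$ be its type. Lemma~\ref{Lem-Interlace} gives
\[y_i\leq\lambda_i\quad(i\leq n),\qquad y_{i+k}\leq p\lambda_i-1\quad(i\leq d),\qquad a_j\leq y_j\quad(j\leq k).\]
Define
\[\eta_i=p\lambda_i-\varepsilon_i-y_{i+k}\qquad(i\in\Z/n).\]
The second inequality says that $\eta_i\geq0$ for $i\notin Z$. Since $d+j+k\equiv j$, the third says that $\eta_i\leq0$ for $i\in Z$. The equality $\ell(Y)=\ell(B)+\ell(Q_k)$ says that $\sum_i\eta_i=0$. Put $\sigma=\sum_{i\notin Z}\eta_i\geq0$. Then the sum of the $\eta_i$ over $Z$ is $-\sigma$, and their sum over any subset of $\Z/n$ is at most $\sigma$.

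The first inequality gives $p\lambda_i\leq\varepsilon_i+\eta_i+\lambda_{i+k}$. Iterating, we obtain
\[p\lambda_i\leq\sum_{m\geq0}p^{-m}(\varepsilon_{i+mk}+\eta_{i+mk}).\]
Sum this over $i\in Z$ and use \eqref{Eq-f}. The inner sum of the $\eta$'s is $-\sigma$ for $m=0$ and for $m=n$, and is at most $\sigma$ for every other $m$. Therefore
\begin{equation}\label{Eq-Defect}
a_1+\dots+a_k\leq f(d,k)-\sigma\Bigl(1-\frac1{p-1}+\frac2{p^n}\Bigr).
\end{equation}
The coefficient of $\sigma$ in parentheses is positive for every $p$, including $p=2$. This proves the inequality. Moreover,
\begin{equation}\label{Eq-fOne}
f(d,1)=\sum_{m\geq1,\ (d+1)\nmid m}p^{-m}=\frac1{p-1}-\frac1{p^{d+1}-1}<1.
\end{equation}

(2) For $i\in\Z/n$, put $z_i=\sum_{m\geq0}p^{-m-1}\varepsilon_{i+mk}\in\Q$. Then $pz_i=\varepsilon_i+z_{i+k}$. So the diagonal matrices
\[\mathrm{diag}(\varepsilon_1,\dots,\varepsilon_n,0^{c-k}),\qquad\mathrm{diag}(z_{1+k},\dots,z_{n+k},0^{c-k})\]
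show that the decreasing rearrangement $\lambda$ of $(z_1,\dots,z_n,0^{c-k})$ lies in $\Sp_{d,c}$. By Proposition~\ref{Prop-Types}, it is the type of a Frobenius lattice.

We have $z_i\geq\frac1p$ for $i\notin Z$, and $z_i\leq\frac1{p(p-1)}\leq\frac1p$ for $i\in Z$. So $\lambda_{d+1},\dots,\lambda_{d+k}$ are the $z_i$ with $i\in Z$. By \eqref{Eq-f}, $a_1+\dots+a_k=f(d,k)$.

(3) For $k=c$ we have $Y=L/\Lambda$, so $y=\lambda$. By \eqref{Eq-Defect}, equality forces $\sigma=0$. Then all the $\eta_i$ vanish, which is \eqref{Eq-Extremal}.
\end{proof}

\section{The cokernel of the Hodge--Tate map}\label{Sec-Main}

\subsection{Comparison with $Q(L)$}

\begin{prop}\label{Prop-Compare}
Let $G$ have dimension $d$, codimension $c$ and triple $(M,N,\varphi_M)$. Then $\omega_{G^\vee}=N/\xi M$ and $\Lie G=M/N$. The lattice $L(G)$ has signature $(d,c)$, and $\Coker(\alpha_G)\cong Q(L(G))$. Thus, if $L(G)$ has type $\lambda$, then
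\[a_j(G)=p\lambda_{d+j}\qquad(1\leq j\leq c).\]
\end{prop}

\begin{proof}
Apply Theorem~\ref{Thm-SW}(2) to the homomorphisms $\Q_p/\Z_p\to G$. For $\Q_p/\Z_p$, the class of $1\in A$ generates $\omega_{\mu_{p^\infty}}$. By functoriality, the composite $T\subset M\to M/\xi M$ agrees with $\alpha_G$ up to a unit independent of $G$. Let $I\subset M/\xi M$ be the $\OC$-span of its image. The map $\alpha_G[\frac1p]$ is surjective \cite[Thm.~12.1.1]{SW20}, and $\Lie G$ is torsion free. So $\omega_{G^\vee}$ is the saturation of $I$ in $M/\xi M$.

Since $T\subset N$, we can form the finitely presented $\OC$-module
\[Q'=(N/\xi M)/I=N/(\xi M+A\cdot T).\]
By \eqref{Eq-Tate}, $Q'/pQ'=Q(L(G))$. By Propositions~\ref{Prop-Q} and~\ref{Prop-Inequality}(1), this module has no direct summand isomorphic to $\OC/p$. Write $Q'$ as a sum of modules $\OC/x$, where $x=0$ is allowed. Then every $x$ has $v(x)<1$, so $Q'=Q(L(G))$.

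In particular $Q'$ is torsion. As $M/N$ is torsion free, $N/\xi M$ is also the saturation of $I$. Hence $\omega_{G^\vee}=N/\xi M$. It follows that $\Lie G=M/N$, that $L(G)$ has signature $(d,c)$, and that $\Coker(\alpha_G)=Q'$. The formula for $a_j(G)$ is Proposition~\ref{Prop-Q}.
\end{proof}

\subsection{Proofs of Theorem \ref{Thm-Class} and Theorem \ref{Thm-Bound}(1), (2)}\label{SSec-Proofs}

By Lemma~\ref{Lem-Realize} and Proposition~\ref{Prop-Compare}, the lattices $L(G)$, for $G$ of dimension $d$ and codimension $c$, are exactly the Frobenius lattices of signature $(d,c)$. Parts (1) and (2) of Theorem~\ref{Thm-Bound} therefore follow from Proposition~\ref{Prop-Inequality}.

Let $\pi:\R^h\to\R^c$ send $\lambda$ to $(p\lambda_{d+1},\dots,p\lambda_h)$. Lemma~\ref{Lem-Unitary} shows that $\PP_{d,c}=\pi(\Sp_{d,c})$, which is a rational convex polytope. By Propositions~\ref{Prop-Types} and~\ref{Prop-Compare}, the set of all $a(G)$ is $\pi(\Sp_{d,c}\cap\Gamma^h)$. It is contained in $\PP_{d,c}\cap\Gamma^c$.

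Conversely, let $a\in\PP_{d,c}\cap\Gamma^c$. Choose a vertex $\lambda$ of the nonempty polytope $\Sp_{d,c}\cap\pi^{-1}(a)$. It is the unique solution of a linear system with rational coefficients and constant terms in $\Gamma$. Hence $\lambda\in\Gamma^h$. This proves Theorem~\ref{Thm-Class}.\qed

\subsection{Proof of Theorem \ref{Thm-Bound}(3)}\label{SSec-Extremal}

The minimal isoclinic group $G_0$ over $\kappa$ of dimension $d$ and codimension $c$ has the covariant Dieudonn\'e module with generators $m_i$, $i\geq1$, and relations
\[m_{i+h}=pm_i,\qquad Fm_i=m_{i+c},\qquad Vm_i=m_{i+d}.\]
We use two known facts about $p$-divisible groups over $\kappa$.
\begin{enumerate}
\item[(i)] The Dieudonn\'e module $D$ of the $p$-torsion is determined up to isomorphism by its canonical type. This is the collection of dimensions of the subspaces obtained from $0$ and $D$ by applying words in $F$ and $V^{-1}$. The result is due to Kraft and Oort; see \cite{Mo}.
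\item[(ii)] A group whose $p$-torsion is isomorphic to $G_0[p]$ is isomorphic to $G_0$ \cite[Thm.~1.2]{Oo}.
\end{enumerate}

Suppose that $a_1(G)+\dots+a_c(G)=f(d,c)$. Then the type $\lambda$ of $L=L(G)$ satisfies \eqref{Eq-Extremal}. In particular $\lambda_1=p\lambda_{d+1}=a_1(G)<1\leq p\lambda_d$, so $\lambda_d>\lambda_{d+1}$. Moreover $\lambda_{i+c}$ is the fractional part of $p\lambda_i$, with indices modulo $h$. Taking the fractional part of $p$ times a number thus maps the finite set $\{\lambda_1,\dots,\lambda_h\}$ onto itself. This map is then bijective, so
\begin{equation}\label{Eq-Blocks}
\lambda_i=\lambda_j\iff\lambda_{i+c}=\lambda_{j+c}.
\end{equation}
Since $\lambda_h\neq\lambda_1$, we get $\lambda_c>\lambda_{c+1}$.

Call $i\in\{1,\dots,h+1\}$ a \emph{break} if $i=1$, $i=h+1$ or $\lambda_{i-1}>\lambda_i$. By \eqref{Eq-Blocks} and the last inequality, if $i\leq d$ is a break then so is $i+c$, and if $i>d$ is a break then so is $i-d$.

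Choose a basis $e_i$ of $\Lambda$ such that the $l_i=x_i^{-1}e_i$ form a basis of $L$, with $v(x_i)=\lambda_i$. The $m_i=\varphi l_i$ form a basis of $\varphi L$. By Theorem~\ref{Thm-SW}(3), the Dieudonn\'e module of $G_\kappa[p]$ is $D=\varphi L/\mathfrak m\varphi L$, with $Fx=\varphi(\varpi x)$ and $Vx=\varphi^{-1}x$. The operators $F$ and $V$ have ranks $d$ and $c$. Let $D^i$ be the span of the $m_j$ with $j\geq i$, so that $D^i=0$ for $i>h$ and $D^i=D$ for $i\leq1$.

Both $(e_i)$ and $(\varphi e_i)$ are bases of $\Lambda$. Hence the coefficient of $l_j$ in $\varpi m_i$ has valuation at least $1+\lambda_j-p\lambda_i$. Likewise, the coefficient of $m_i$ in $l_j$ has valuation at least $p\lambda_i-\lambda_j$. By \eqref{Eq-Extremal} and $\lambda_1<1$, this has the following consequences in $D$:
\begin{itemize}
\item $m_j$ occurs in $Fm_i$ only if $i\leq d$ and $\lambda_j\leq\lambda_{i+c}$;
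\item $m_i$ occurs in $Vm_j$ only if $i>d$ and $\lambda_{i-d}\leq\lambda_j$.
\end{itemize}
So $FD^i\subset D^{i+c}$ and $VD^i\subset D^{i+d}$ for every break $i$. Comparing ranks, we get $\ker F=\mathrm{im}\,V=D^{d+1}$. Comparing dimensions, we then get
\[FD^i=D^{i+c},\qquad V^{-1}D^i=D^{i-d}\]
for every break $i$. The subspaces $D^i$ with $i$ a break are therefore stable under $F$ and $V^{-1}$.

The same formulas hold for $G_0[p]$. Thus $G_\kappa[p]$ and $G_0[p]$ have the same canonical type. By (i) and (ii), $G_\kappa\cong G_0$.\qed

\section{Subgroups of small degree and examples}\label{Sec-Subgroups}

\subsection{Proof of Theorem \ref{Thm-Subgroups}}\label{SSec-Subgroups}

\begin{prop}\label{Prop-Subgroups}
If $L=L(G)$ has type $\lambda$, then for $1\leq r\leq h$,
\[\delta_r(G)=(p-1)(\lambda_{h-r+1}+\dots+\lambda_h).\]
\end{prop}

\begin{proof}
The closed flat subgroups of $G[p]$ of order $p^r$ are the schematic closures $H_S$ of the $r$-dimensional subspaces $S\subset G[p](C)=T/pT$. Put
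\[\Lambda_S=S\otimes\Ob,\qquad L_S=L\cap(S\otimes C^\flat).\]
Then $L_S$ is a direct summand of $L$, and $\varphi L_S=\varphi L\cap(S\otimes C^\flat)$ is a direct summand of $\varphi L$. We first show that
\begin{equation}\label{Eq-Degree}
\deg H_S=(p-1)\,\ell(L_S/\Lambda_S).
\end{equation}

Let $M'\subset M$ and $N'\subset N$ be the preimages of $\varphi L_S$ and $L_S$. Lifting a basis of $\varphi L$ adapted to $\varphi L_S$ shows that $M'$ is free. We have $\xi M'\subset N'\subset M'$ and $\varphi_MN'=M'$. So $(M',N',\varphi_M)$ corresponds to a $p$-divisible group $G'$, whose Tate module is the preimage of $S$ in $T$.

The maps $p:M\to M'$ and $M'\subset M$ give homomorphisms $G\to G'$ and $G'\to G$. Both composites are multiplication by $p$, so these are isogenies. The kernel of the first has $C$-points $S$, and is therefore $H_S$. The module $\omega_{H_S}$ is the cokernel of the dual of $\Lie G\to\Lie G'$. By Proposition~\ref{Prop-Compare},
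\[\deg H_S=\ell\bigl(\Coker(\Lie G\to\Lie G')\bigr)=\ell\bigl(M'/(N'+pM)\bigr)=\ell(\varphi L_S/L_S).\]
Lemma~\ref{Lem-Triangle}, applied in $S\otimes C^\flat$, now gives \eqref{Eq-Degree}.

Let $s_1,\dots,s_r$ be a basis of $S$. Since $L_S$ is a direct summand of $L$, the length $\ell(L_S/\Lambda_S)$ is the largest $v(x)$ such that $s_1\wedge\dots\wedge s_r\in x\cdot\wedge^rL$. As $S$ varies, these wedge products generate $\wedge^r\Lambda$. The minimum of $\ell(L_S/\Lambda_S)$ is thus the largest $v(x)$ such that $\wedge^r\Lambda\subset x\cdot\wedge^rL$. This is $\lambda_{h-r+1}+\dots+\lambda_h$.
\end{proof}

For $1\leq r\leq c$, Propositions~\ref{Prop-Subgroups} and~\ref{Prop-Compare} give
\[\delta_r(G)-\delta_{r-1}(G)=(p-1)\lambda_{h-r+1}=\frac{p-1}p\,a_{c+1-r}(G).\]
Summing, we get $\delta_c(G)=\frac{p-1}p\,\ell(\Coker(\alpha_G))$. The last assertion of Theorem~\ref{Thm-Subgroups} now follows from Theorem~\ref{Thm-Bound} with $k=c$.\qed

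\subsection{Examples}\label{SSec-Examples}

\begin{proof}[Proof of Corollary \ref{Cor-Bound}]
Part (1) follows from Theorem~\ref{Thm-Bound} with $k=1$ and from \eqref{Eq-fOne}.

In (2) we have $c=d=g$. The cokernel of $\wedge^g\alpha_G$ is cyclic, of length $a_1(G)+\dots+a_g(G)$. This is at most
\[f(g,g)=g\sum_{m\ \mathrm{odd}}p^{-m}=\frac{gp}{p^2-1}.\]
For optimality, take an elliptic curve $E$ over $W(\F_{p^2})$ with supersingular reduction. The Newton polygon of multiplication by $p$ on its formal group shows that every nonzero $p$-torsion point has valuation $\frac1{p^2-1}$. So every subgroup of order $p$ has degree $\frac1{p+1}$. By Theorem~\ref{Thm-Subgroups}, $a_1(E[p^\infty])=\frac p{p^2-1}$. Hence $E^g$ attains the bound.
\end{proof}

\begin{exam}\label{Ex-DimOne}
Let $d=1$. For a perturbation of rank one, Horn's conditions reduce to the trace identity and the interlacing of eigenvalues. So $\Sp_{1,c}$ is defined by
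\[\lambda_h\geq0,\qquad p\lambda_{i+1}\leq\lambda_i\quad(i<h),\qquad\sum_i\lambda_i=\frac1{p-1}.\]
Eliminating $\lambda_1$, we find that $\PP_{1,c}$ is the simplex
\[a_c\geq0,\qquad pa_{j+1}\leq a_j\quad(j<c),\qquad pa_1+\sum_{j=1}^ca_j\leq\frac p{p-1}.\]
In particular, for $c\geq2$ the bounds of Theorem~\ref{Thm-Bound} do not by themselves cut out the polytope.
\end{exam}

\begin{exam}
Let $c=1$. Taking $U=1$ shows that $0\in\PP_{d,1}$. By convexity and Corollary~\ref{Cor-Bound},
\[\PP_{d,1}=\Bigl[0,\ \frac1{p-1}-\frac1{p^{d+1}-1}\Bigr].\]
\end{exam}

Theorem~\ref{Thm-Class} concerns groups without additional structure. For abelian schemes we have determined the maximal length of the cokernel, but not the full set of types.

\begin{ques}
Which points of $\PP_{g,g}$ come from principally polarized abelian schemes over $\OC$? Are they the points with coordinates in $\Gamma$ obtained by taking $U$ in the compact symplectic group and $P$ the projector onto a Lagrangian subspace?
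\end{ques}

\end{document}
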